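\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\LL{{\mathbb L}}
\def\Ql{{\Q_\ell}}
\def\Zl{{\Z_\ell}}
\def\Zh{{\widehat\Z}}
\def\pih{{\widehat\pi}}
\def\G{{\Gamma}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cG{{\mathcal G}}
\def\M{{\mathcal M}}
\def\fp{{\mathfrak p}}
\def\ft{{\mathfrak t}}
\def\alg{{\mathrm{alg}}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[On virtual sections of the Birman exact sequence]{On virtual sections of the profinite Birman exact sequence}
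\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in genus $g\ge3$ the profinite Birman exact sequence splits over no finite-index subgroup of the mapping class group or of the Torelli group. This removes the hypothesis on the Johnson subgroup from a theorem of Luo and Watanabe \cite{lw}, and settles the genus three case left open by Chen \cite{chen_torelli} and Chen and Salter \cite{chen_salter}. We also show that over every finite \'etale cover of $\M_{g,n/\C}$, $g\ge 3$, the profinite sections of the universal curve are the tautological ones, and we determine all $(g,n)$ for which the Birman exact sequence virtually splits. The main tool is a maximum principle for simple loops on a surface.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Write $S_g$ for the closed oriented surface of genus $g$, $\pi$ for its fundamental group, and $\G_{g,n}$ for its pure mapping class group with marked points $x_1,\dots,x_n$. The Torelli group $T_{g,n}$ consists of the classes acting trivially on $H_1(S_g;\Z)$. The index $n$ is dropped when it is $0$. For $g\ge2$, a subgroup $\G$ of $\G_g$ and its preimage $\G'$ in $\G_{g,1}$ fit into the Birman exact sequence
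\begin{equation}\label{birman}
1\to\pi\to\G'\to\G\to1.
\end{equation}
Since $\pih$ has trivial center, the profinite completion of this sequence is exact \cite{anderson}:
\begin{equation}\label{profinite}
1\to\pih\to\widehat{\G'}\to\widehat\G\to1.
\end{equation}
A section of (\ref{birman}) induces one of (\ref{profinite}).

For $\G=\G_g$, torsion prevents (\ref{birman}) from splitting \cite[Cor.~5.11]{fm}. Chen \cite{chen_torelli} showed that it does not split for $\G=T_g$ when $g\ge4$, and left $g=3$ open. Chen and Salter \cite{chen_salter} extended this to the finite-index subgroups of $T_g$, again for $g\ge4$. Less is known about (\ref{profinite}). It does not split for $\G=\G_g$ and $g\ge4$ by work of Hain \cite{hain_rational} and Watanabe \cite{wat}. Luo and Watanabe \cite{lw} proved that it does not split when $g\ge3$ and $\G$ is a finite-index subgroup of $\G_g$ containing the Johnson subgroup $K_g$.

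In this paper we treat arbitrary finite-index subgroups.

\begin{bigtheorem}\label{main}
Suppose that $g\ge3$ and that $\G\subset\G_g$ contains a finite-index subgroup of $T_g$. Then neither (\ref{birman}) nor (\ref{profinite}) splits. The sequence (\ref{profinite}) remains nonsplit when its kernel is replaced by the maximal pro-$\ell$ quotient of $\pih$, for any prime $\ell$.
\end{bigtheorem}

The bound on $g$ is sharp, since a Weierstrass point gives a virtual section in genus two. The obstruction lies in the $3$-step nilpotent quotient of $\pi$ (Theorem \ref{nilpotent}), so it also applies to the Malcev Lie algebra $\ft_{g,n}$ of $T_{g,n}$ and to the graded Lie algebra of its lower central series.

\begin{bigcorollary}\label{lie}
Suppose that $g\ge3$. Over any field of characteristic zero, $\ft_{g,1}\to\ft_g$ has no continuous Lie algebra section, and $\Gr^\bullet_L\ft_{g,1}\to\Gr^\bullet_L\ft_g$ has no graded Lie algebra section.
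\end{bigcorollary}

For $\Sp_{2g}$-equivariant graded sections, this is due to Hain \cite{hain_inf} when $g\ge4$ and to Luo and Watanabe \cite{lw} when $g=3$. Our second main result concerns pointed curves.

\begin{bigtheorem}\label{sections}
Suppose that $g\ge3$ and $n\ge0$. Let $M$ be a connected finite \'etale cover of the moduli stack $\M_{g,n/\C}$, and let $C\to M$ be the pullback of the universal complete curve. Then every continuous section of $\pi_1^\alg(C)\to\pi_1^\alg(M)$ is $\pih$-conjugate to exactly one of the $n$ tautological sections.
\end{bigtheorem}

This is a profinite analog of the theorem of Earle and Kra \cite{ek} on holomorphic sections. Chen classified the sections of the discrete extension over $\G_{g,n}$ for $g\ge3$ \cite{chen_n}, and over $T_{g,n}$ for $g\ge4$ \cite{chen_torelli}. Luo and Watanabe \cite{lw_section} classified the sections of the \emph{arithmetic} fundamental group over $\M_{g,n}$, its level covers and its generic point, using weights and Mochizuki's Hom theorem. Theorem \ref{sections} allows every finite \'etale cover and involves no Galois action. Finally, we settle virtual splitting for all types $(g,n)$.

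\begin{bigtheorem}\label{all}
Suppose that $2g-2+n>0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\G_{g,n+1}\to\G_{g,n}$ has a section over some finite-index subgroup;
\item[(ii)] $\widehat{\G_{g,n+1}}\to\widehat{\G_{g,n}}$ has a continuous section over some open subgroup;
\item[(iii)] $g\le1$ or $(g,n)=(2,0)$.
\end{enumerate}
\end{bigtheorem}

The proof in \cite{lw} uses the fact that a finite-index subgroup containing $K_g$ has the same relative completion as $\G_g$. No such fact is available in general. Our substitute is a maximum principle (Lemma \ref{max}), which controls the homology of an arbitrary finite cover of a surface just enough for our purposes. We use bounding pair maps throughout, and we do not decide whether (\ref{birman}) splits over $K_g$ itself.

Here is an outline of the proof of Theorem \ref{main}. Following Mess \cite{mess} and Chen and Salter \cite{chen_salter}, we restrict a hypothetical section to the subgroups that push a handle around its complement. The maximum principle shows that the section responds to such a push, in homology, through a single scalar $\kappa$. A relation among bounding pair maps gives $\kappa=1/(g-1)$. The surface relation in the handle-pushing subgroup gives $\kappa^2-2(g-1)\kappa+1=0$, which is a nilpotent form of the diagonal class obstruction used in \cite{chen_salter}. These equations are incompatible for $g\ge3$. Theorem \ref{sections} is reduced to Theorem \ref{main} by studying the point-pushing subgroups in all finite covers of the fiber.

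\section{The mapping class groups and simple loops}\label{loops}
Let $g\ge2$, put $S=S_g$, and let $F$ be a field of characteristic zero. Set $H=H_1(S;F)$, with intersection form $\langle\,,\rangle$. The homology class of a loop $\gamma$ is $\bar\gamma$, and group commutators are $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$. We regard $\G_{g,1}$ as a subgroup of $\Aut(\pi)$, with $\gamma\in\pi$ acting by conjugation. Standard facts on mapping class groups can be found in \cite{fm}.

\subsection{Simple loops}
Let $\Sigma$ be $S$ with finitely many points (possibly none) removed, and put $G=\pi_1(\Sigma,*)$. Denote by $\cS\subset G$ the set of classes of nonseparating simple loops. It is a single orbit of the pure mapping class group of $(\Sigma,*)$, and is therefore stable under conjugation. Two elements $\alpha,\beta\in\cS$ \emph{cross} if they have simple representatives meeting only at $*$, transversally. In that case $D(\beta)=\beta\alpha$, where $D$ is a left or right Dehn twist about a curve parallel to $\alpha$. Hence $\beta\alpha^k\in\cS$ and
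\begin{equation}\label{identity}
D^k(\beta^k)=(\beta\alpha^k)^k=(\beta\alpha^k\beta^{-1})(\beta^2\alpha^k\beta^{-2})\cdots(\beta^k\alpha^k\beta^{-k})\,\beta^k.
\end{equation}
For any twist $D$ about a nonseparating curve and any $\gamma\in G$,
\begin{equation}\label{twistpower}
D^k(\gamma)\gamma^{-1}\text{ is a product of $k$-th powers of elements of $\cS$.}
\end{equation}

Present $S$ as the double cover of the Riemann sphere branched at $1,2,\dots,2g+1,\infty$, with $*$ over $\infty$. For $1\le i\le 2g$, let $\gamma_i$ be the preimage of the vertical ray going up from the branch point $i$. These loops cross pairwise, their classes form a basis of $H_1(S;\Z)$, and their complement is a disc. We place the punctures in that disc.

\begin{lemma}\label{generation}
If $g\ge3$, the pure mapping class group of $(\Sigma,*)$ is generated by elements that each fix at least two of the $\gamma_i$.
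\end{lemma}
\begin{proof}
The Humphries generators of $\G_{g,1}$ \cite[\S4.4]{fm} are the twists about the preimages of the segments $[i,i+1]$, $1\le i\le2g$, and about one lift of a circle around $[1,4]$. Each of the former curves meets at most two of the loops, and the latter misses $\gamma_5$ and $\gamma_6$. The kernel of the map forgetting the punctures is generated by pushes of one puncture along loops that meet $\bigcup\gamma_i$ at most once.
\end{proof}

\subsection{The maximum principle}
\begin{lemma}\label{max}
Let $N$ be a normal subgroup of finite index in $G$ containing all $e$-th powers, where $e\ge1$. Let $f$ be a homomorphism from $N$ to an $F$-vector space containing $H$, with $f(\gamma^e)\in F\bar\gamma$ for all $\gamma\in\cS$. Then there is $\kappa\in F$ such that $f_0(\nu):=f(\nu)-\kappa\bar\nu$ has the following properties:
\begin{enumerate}
\item $f_0(\gamma^e)=0$ for all $\gamma\in\cS$;
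\item $f_0$ vanishes on the image of the transfer $H_1(G)\to H_1(N)$;
\item $f_0\circ D^e=f_0$ for every twist $D$ about a nonseparating curve.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f(\gamma^e)=e\,\kappa(\gamma)\bar\gamma$ for $\gamma\in\cS$. If $\alpha$ and $\beta$ cross, apply $f$ to (\ref{identity}) with $k=e$. Comparing the coefficients of $\bar\beta$ and $\bar\alpha$ gives
$$\kappa(\beta)=\kappa(\beta\alpha^e)=\frac1e\sum_{i=1}^e\kappa(\beta^i\alpha\beta^{-i}).$$
Choose a finite generating set $\cG\subset\cS$ of $G$ that is connected under the relation of crossing. For instance, take the $\gamma_i$ and parallel copies of $\gamma_1$ passing between the punctures. For $\beta\in\cG$, the function $\kappa_\beta(\eta)=\kappa(\eta\beta\eta^{-1})$ is defined on the finite group $G/N$. Whenever $\alpha,\beta\in\cG$ cross, we have
$$\kappa_\beta(\eta)=\frac1e\sum_{i=1}^e\kappa_\alpha(\eta\beta^i).$$

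Fix a $\Q$-linear map $\lambda:F\to\Q$. Take the maximum of $\lambda\kappa_\beta(\eta)$ over all $\beta\in\cG$ and $\eta\in G/N$, and let $E_\beta$ be the set where $\lambda\kappa_\beta$ attains this value. Then $E_\beta\beta^i\subset E_\alpha$ for all $i$ when $\alpha$ and $\beta$ cross. So the sets $E_\beta$ coincide, are nonempty, and are stable under right multiplication by $\cG$. Hence they equal $G/N$. As $\lambda$ was arbitrary, all the $\kappa_\beta$ are equal to one constant $\kappa$.

The transfer of $\beta\in\cG$ is rationally $\frac1e\sum_{\eta\in G/N}\eta\beta^e\eta^{-1}$, and $f$ sends it to $[G:N]\kappa\bar\beta$. This proves (2), and shows that $\kappa$ does not depend on $\cG$. Every element of $\cS$ belongs to some such $\cG$, so (1) holds. Property (3) follows from (1) and (\ref{twistpower}).
\end{proof}

\section{The Malcev completion and nilpotent sections}
Let $\cP$ be the group of $F$-points of the Malcev completion of $\pi$. Denote its lower central series by $\cP=\cP^1\supset\cP^2\supset\cdots$, and put $\fp_m=\cP^m/\cP^{m+1}$. By Labute's theorem \cite{labute},
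$$\bigoplus\nolimits_m\fp_m=\LL(H)/(\theta),$$
where $\LL(H)$ is the free Lie algebra and $\theta=\sum[a_i,b_i]$ for a basis with $\langle a_i,b_i\rangle=1$ and all other pairings zero. For $\phi\in T_{g,1}$, the map $y\mapsto\phi(y)y^{-1}$ induces a derivation $\tau(\phi)$ of degree $1$ of this Lie algebra. If $\tau(\phi)=0$, it induces a derivation $\tau_2(\phi)$ of degree $2$. These are the Johnson homomorphisms, and $\tau_2([\phi,\psi])=[\tau(\phi),\tau(\psi)]$.

A \emph{nilpotent section} over $\G\subset\G_g$ is a map $z:\G'\to\cP/\cP^4$ such that
\begin{equation}\label{cocycle}
z(\phi\psi)=z(\phi)\,\phi(z(\psi)),\qquad z(\gamma)=\gamma^{-1}\quad(\gamma\in\pi).
\end{equation}
These conditions say that $\phi\mapsto z(\phi)\phi$ descends to a section of the pushout of (\ref{birman}) along $\pi\to\cP/\cP^4$.

\begin{theorem}\label{nilpotent}
If $g\ge3$ and $\G$ has finite index in $T_g$, then there is no nilpotent section over $\G$.
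\end{theorem}

Until the end of \S\ref{handles}, assume that $g\ge3$ and that such a $z$ exists. After shrinking $\G$, we may assume that it is normal in $T_g$, of index $e$.

\subsection{Two identities}
The reduction $u:\G'\to H$ of $z$ is a homomorphism. Since $\phi\psi=[\phi,\psi]\psi\phi$, it follows from (\ref{cocycle}) that the class of $z([\phi,\psi])$ in $\fp_2$ is
\begin{equation}\label{degree2}
[u(\phi),u(\psi)]+\tau(\phi)u(\psi)-\tau(\psi)u(\phi).
\end{equation}
Suppose next that $\phi,\psi\in\G'$ commute and that $\tau(\psi)=0$ and $u(\psi)=0$. Let $w\in\fp_2$ be the class of $z(\psi)$. The equality $z(\phi)\phi(z(\psi))=z(\psi)\psi(z(\phi))$ then reads
\begin{equation}\label{degree3}
[u(\phi),w]+\tau(\phi)w=\tau_2(\psi)u(\phi)\quad\text{in }\fp_3.
\end{equation}

\subsection{Change of base point}
Extend $u$ to $T_{g,1}$ by $u(\phi)=u(\phi^e)/e$. The extension is additive on commuting elements and invariant under conjugation by $\pi$. It satisfies $u(\gamma\phi)=u(\phi)-\bar\gamma$ for $\gamma\in\pi$.

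Let $\phi$ be a diffeomorphism that acts trivially on $H$ and fixes a point $p$. It determines $\phi_p\in T_{g,1}$ up to conjugation by $\pi$, so $u_p(\phi):=u(\phi_p)$ is well defined. Suppose that $\phi$ also fixes $p'$, and identify the two fundamental groups by a path $\epsilon$ from $p$ to $p'$. Then
\begin{equation}\label{basepoint}
\phi_{p'}=\gamma\phi_p\quad\text{and}\quad u_{p'}(\phi)=u_p(\phi)-\bar\gamma,\qquad\text{where }\gamma=\epsilon\cdot\phi(\epsilon)^{-1}.
\end{equation}

\section{The handle-pushing subgroups}\label{handles}
A \emph{handle} is a one-holed torus $B\subset S$. Let $A$ be the closure of its complement, of genus $h=g-1\ge2$. We have decompositions $H=H_A\oplus H_B$ and $\theta=\theta_A+\theta_B$, and we write $v=v_A+v_B$ for $v\in H$. Choose the symplectic basis so that $\theta_A=\sum_{i\le h}[a_i,b_i]$. Take the base point $p$ on $\partial B$.

Cap off $A$ with a disc to get a closed surface $A_+$, and put $G=\pi_1(A_+)$. Pushing the disc around $A_+$ and extending by the identity on $B$ gives a subgroup $\Pi_B\subset T_{g,1}$. It is a central extension
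$$1\to\langle t\rangle\to\Pi_B\xrightarrow{\ q\ }G\to1,$$
where $\xi\in\Pi_B$ acts on $G$ as conjugation by $q(\xi)$. Here $t$ is the left or right twist about $\partial B$, chosen so that $\tau_2(t)v=[\theta_A,v_A]$. Write $\bar\xi\in H_A$ for the class of $q(\xi)$.

\subsection{The surface relation}
For $m\in H_A$, define a derivation $\tau_m$ of $\LL(H)$ by
$$\tau_m v=[m,v]-\langle m,v\rangle\theta_A\quad(v\in H_A),\qquad \tau_mH_B=0.$$
Then $\tau(\xi)$ is induced by $\tau_{\bar\xi}$. Indeed, the action of $\xi$ on the free group $\pi_1(A)$ gives a derivation of $\LL(H_A)$ that kills $\theta_A$ and is congruent to $[\bar\xi,\cdot\,]$ modulo $\theta_A$, and these two conditions determine it. For $a,b,v\in H_A$ one computes
$$[\tau_a,\tau_b]v=[[a,b],v]-2\langle a,b\rangle[\theta_A,v]+[\langle b,v\rangle a-\langle a,v\rangle b,\theta_A].$$
Summing over the basis gives $\sum_{i\le h}[\tau_{a_i},\tau_{b_i}]=(2-2h)\tau_2(t)$.

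Put $\Lambda=\Pi_B\cap\G'$ and $N=q(\Lambda)$. Then $N$ is normal in $G$ and contains all $e$-th powers. Let $\tilde A\to A_+$ be the corresponding cover, of degree $d$. Lift a standard system of generators of $\pi_1(\tilde A)$ to elements $\xi_j,\eta_j\in\Lambda$. Then $\prod_j[\xi_j,\eta_j]=t^k$ for some $k$, and $\sum_j\bar\xi_j\wedge\bar\eta_j=d\sum_{i\le h}a_i\wedge b_i$. Applying $\tau_2$ shows that $k=(2-2h)d$. In particular $k\ne0$, so $u(t)=0$.

Let $kw\in\fp_2$ be the class of $z(t^k)$. By (\ref{degree2}),
\begin{equation}\label{relation}
(2-2h)d\,w=\sum_j\Big([u(\xi_j),u(\eta_j)]+\tau(\xi_j)u(\eta_j)-\tau(\eta_j)u(\xi_j)\Big).
\end{equation}
If $\phi\in T_{g,1}$ is supported in $A$, then (\ref{degree3}), applied to $\phi^e$ and $t^k$, gives
\begin{equation}\label{commute}
[u(\phi),w]+\tau(\phi)w=[\theta_A,u(\phi)_A].
\end{equation}

\begin{lemma}\label{side}
We have $w=r\theta_A$ for some $r\in F$. Every $\phi\in T_{g,1}$ supported in $A$ satisfies $(r+1)u(\phi)_A=0$ and $r\,u(\phi)_B=0$. In particular, $u_p(\phi)\in H_B\cup H_B^\perp$.
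\end{lemma}
\begin{proof}
The kernel of the bracket $H\otimes\Lambda^2H\to\LL_3(H)$ is $\Lambda^3H$, and its nonzero elements are tensors of rank at least $3$. Hence
\begin{equation}\label{rank}
[v,y]+[v',y']=0\ \Longrightarrow\ v\otimes y+v'\otimes y'=0\qquad(v,v'\in H,\ y,y'\in\Lambda^2H).
\end{equation}

Since $B$ has genus one, we can represent $w$ by $w_A+w'$ with $w_A\in\Lambda^2H_A$ and $w'\in[H_A,H_B]$. Take $\xi\in\Pi_B$ and write $u=u(\xi)$. In $\LL(H)$, the two sides of (\ref{commute}) differ by $[v,\theta]$ for some $v\in H$. We sort this equation by the number of letters from $H_B$. Three letters give $v_B=0$. Two, one and zero letters then give
\begin{align}
[u_B,w']&=[v_A,\theta_B],\label{two}\\
\tau_{\bar\xi}w'+[u_A,w']+[u_B,w_A]&=0,\label{one}\\
\tau_{\bar\xi}w_A+[u_A,w_A]+[u_A,\theta_A]&=[v_A,\theta_A].\label{zero}
\end{align}
The bracket $y_1\otimes y_2\otimes y_3\mapsto[y_1,[y_2,y_3]]$ is injective on $H_B\otimes H_B\otimes H_A$ and on $H_A\otimes H_A\otimes H_B$. View (\ref{two}) in $H_B\otimes(H_B\otimes H_A)$. Its left side has rank at most $1$, and its right side has rank $2$ unless $v_A=0$. So $v_A=0$ and $u_B\otimes w'=0$.

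Write $w'=[m,a_g]+[m',b_g]$ and suppose that $m\ne0$. Then $u_B=0$, and the coefficient of $a_g$ in (\ref{one}) gives
$$(\bar\xi+u_A)\otimes m-m\otimes\bar\xi=\langle\bar\xi,m\rangle\theta_A.$$
The tensor $\theta_A$ has rank $2h\ge4$. Hence $\langle\bar\xi,m\rangle=0$ for all $\xi$, which is impossible. So $m=0$, and likewise $m'=0$.

Define the contraction $\iota_\xi[a,b]=\langle\bar\xi,a\rangle b-\langle\bar\xi,b\rangle a$. Equation (\ref{zero}) becomes
$$[\bar\xi+u_A,w_A]+[\iota_\xi w_A+u_A,\theta_A]=0.$$
If $w_A\notin F\theta_A$, then (\ref{rank}) gives $\iota_\xi w_A=-u_A=\bar\xi=\iota_\xi(-\theta_A)$ for all $\xi$. This forces $w_A=-\theta_A$, a contradiction. Thus $w=r\theta_A$.

Finally, if $\phi$ is supported in $A$, then $\tau(\phi)\theta_A=0$. So (\ref{commute}) says that $[(r+1)u(\phi)_A+ru(\phi)_B,\theta_A]=0$ in $\fp_3$. Since $\theta_A$ and $\theta$ are independent, (\ref{rank}) gives the claim.
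\end{proof}

\subsection{The displacement of a section}
Since $u(t)=0$, the formula $f(q(\xi))=u(\xi)+\bar\xi$ defines a map $f:G\to H$. It is a homomorphism on $N$, and $f(\gamma^e)=ef(\gamma)$.

Suppose that a loop representing $\gamma\in G$ misses a point $p'\in A$. Then there is a push $\xi$ with $q(\xi)=\gamma$ that is supported near the loop and the disc, and is isotopic to the identity on $A_+$ relative to $p'$. Apply (\ref{basepoint}) with a path in $A$. In $G$ the loop $\epsilon\cdot\xi(\epsilon)^{-1}$ must equal $\gamma^{-1}$, because $G$ has trivial center. Hence
\begin{equation}\label{far}
f(\gamma)=u_{p'}(\xi).
\end{equation}

\begin{lemma}\label{scalar}
For every handle $B$ and every nonseparating simple loop $\gamma\in G$, we have $f(\gamma)=\bar\gamma/h$.
\end{lemma}
\begin{proof}
We can push along $\gamma$ by a bounding pair map $\xi=D_cD_{c'}^{-1}$. The curves $c,c'$ cut $S$ into a piece of genus $1$ containing $B$ and a piece of genus $g-2\ge1$. Let $R$ be either piece, with the twisting annuli removed, and put $v=u_{p'}(\xi)$ for $p'\in R$. Thus $v$ is $f(\gamma)-\bar\gamma$ or $f(\gamma)$.

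Let $m$ be a nonseparating curve of $R$. Choose a curve $m'\subset R$ meeting it once, and let $m''$ be a band sum of $m'$ with a boundary curve of $R$ that still meets $m$ once. Neighborhoods of $m\cup m'$ and $m\cup m''$ are handles disjoint from the support of $\xi$, and their homology groups intersect in $F\bar m$. If $\langle v,\bar m\rangle\ne0$, then Lemma \ref{side} puts $v$ in both groups, which is absurd. So $\langle f(\gamma),\bar m\rangle=\langle v,\bar m\rangle=0$. The classes $\bar m$ from the two pieces span $\bar\gamma^\perp$, so $f(\gamma)\in F\bar\gamma$.

By Lemma \ref{max} for the surface $A_+$, there is a scalar $\kappa_B$ with $f(\gamma)=\kappa_B\bar\gamma$ for all such $\gamma$. Now take $g-1$ disjoint handles $B_i$, indexed modulo $g-1$. Their complement is a torus with $g-1$ holes. Choose parallel nonseparating curves $c_i$ on this torus so that $B_i$ is the only handle between $c_i$ and $c_{i+1}$. The maps $\xi_i=D_{c_i}D_{c_{i+1}}^{-1}\in\Pi_{B_i}$ commute, and their product is the identity. By cyclic symmetry they have the same class $\bar\xi\ne0$. For $p\in\partial B_1$ we have $u_p(\xi_1)=(\kappa_{B_1}-1)\bar\xi$, and $u_p(\xi_i)=\kappa_{B_i}\bar\xi$ for $i\ne1$ by (\ref{far}). Therefore
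$$\kappa_{B_1}+\dots+\kappa_{B_{g-1}}=1.$$
Any handle belongs to a family of $g$ disjoint handles, and this equation holds for every $g-1$ members of the family. Hence $\kappa_B=1/(g-1)$.
\end{proof}

Put $\kappa=1/h$. For $\xi$ as in the proof, $u(\xi)_A=(\kappa-1)\bar\xi\ne0$. By Lemma \ref{side}, it follows that $w=-\theta_A$ and that $f$ takes values in $H_A$. Set $f_0(\nu)=f(\nu)-\kappa\bar\nu$ for $\nu\in N$. The coordinates of $f_0$ are classes in $H^1(\tilde A;F)$.

\begin{lemma}\label{cup}
The cup product of a coordinate of $f_0$ with another such coordinate, or with a class pulled back from $A_+$, is zero.
\end{lemma}
\begin{proof}
For pulled back classes this is Lemma \ref{max}(2), by Poincar\'e duality.

Let $B'$ be a handle in the interior of $A$, and put $Z=H_{B'}\cup H_{B'}^\perp$. If $\nu\in N$ is a loop in $A_+-B'$, then $f(\nu)\in Z$ by (\ref{far}) and Lemma \ref{side}. Let $D$ be the twist about a nonseparating curve $m\subset A$, and apply the same remark to $D^{je}(B')$ and $D^{je}(\nu)$. By Lemma \ref{max}(3), we obtain $D^{-je}f_0(\nu)+\kappa\bar\nu\in Z$, that is,
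$$f(\nu)+je\langle f_0(\nu),\bar m\rangle\bar m\in Z\qquad\text{for all }j\in\Z.$$
Infinitely many of these vectors lie in the same one of the two subspaces. So $\langle f_0(\nu),\bar m\rangle=0$ or $\bar m\in Z$. The class $\bar m$ can be any primitive vector of $H_1(A;\Z)$, and these vectors are not contained in a union of three proper subspaces of $H_A$. Hence $f_0(\nu)=0$.

Every conjugate of $\nu$ in $G$ is a loop in the complement of a handle $\xi(B')$ with $\xi\in\Pi_B$. So $f_0$ vanishes on each component of the preimage of $A_+-B'$ in $\tilde A$. Since $h\ge2$, there are two disjoint choices of $B'$, and the two preimages form an open cover of $\tilde A$. Classes that vanish on both members of this cover have zero cup product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilpotent}]
On $\Lambda$ we have $u(\xi)=(\kappa-1)\bar\xi+f_0(q(\xi))$, and $\tau(\xi)$ depends linearly on $\bar\xi$. The right side of (\ref{relation}) is a combination of cup products evaluated on the fundamental class of $\tilde A$. By Lemma \ref{cup}, all terms involving $f_0$ vanish. What remains is
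$$d\sum_{i\le h}\Big((\kappa-1)^2[a_i,b_i]+(\kappa-1)(\tau_{a_i}b_i-\tau_{b_i}a_i)\Big)=d\big((\kappa-1)^2+(2-2h)(\kappa-1)\big)\theta_A.$$
The left side is $-(2-2h)d\,\theta_A$, and $\theta_A\ne0$ in $\fp_2$. Therefore $\kappa^2-2h\kappa+1=0$. Since $\kappa=1/h$, this says that $h^2=1$, a contradiction.
\end{proof}

\section{The profinite surface group}
In this section $g\ge2$, $\ell$ is a prime, and $\cS\subset\pi$ is as in \S\ref{loops}. The group $\pih$ is torsion free. We regard $\Zl$ as a factor of $\Zh$, and write $\sigma_\ell$ for the pro-$\ell$ component of $\sigma\in\pih$. The closed subgroup generated by $\gamma\in\cS$ is $\gamma^{\Zh}\cong\Zh$, and it injects into $H_1(S;\Zh)$.

For an open normal subgroup $U\subset\pih$, let $X_U\to S$ be the corresponding cover, and put $V_U=H_1(X_U;\Ql)$. For $\sigma\in\pih$, define $[\sigma]_U\in V_U$ as $1/k$ times the class of $\sigma^k$, for any $k\ge1$ with $\sigma^k\in U$. Then $[\sigma]_U=[\sigma_\ell]_U$. We need two facts about lifts of simple loops.

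\smallskip
(A) For $\gamma\in\cS$, the class $[\eta\gamma\eta^{-1}]_U$ is a fixed positive multiple of the class of the lift of $\gamma$ through the sheet $U\eta$. Suppose that $\alpha$ and $\beta$ cross. Their lifts meet only over the base point, always with the same sign. So there is a constant $c\ne0$, independent of $\eta$ and $\eta'$, such that
$$\big\langle[\eta\alpha\eta^{-1}]_U,[\eta'\beta\eta'^{-1}]_U\big\rangle=\begin{cases}c&\text{if }U\eta\alpha^{\Zh}\cap U\eta'\beta^{\Zh}\ne\emptyset,\\0&\text{otherwise.}\end{cases}$$

(B) Let $D$ be the twist about a curve parallel to $\gamma$. For sufficiently divisible $k$, the power $D^k$ is trivial on $\pih/U$ and acts on $V_U$ as $1+k\mathsf n$. Here $\mathsf nv$ is a fixed nonzero rational multiple of $\sum\langle v,\tilde\gamma\rangle\tilde\gamma$, summed over the lifts of $\gamma$. For rational $v$, the number $\langle v,\mathsf nv\rangle$ is the same multiple of a sum of squares. So the kernel of $\mathsf n$ is the orthogonal complement of the lifts, and the image is their span; compare \cite[\S2]{bps}. The same holds for the compactification of a finite regular cover of a punctured surface. Moreover, for $\eta\in\pih$, sufficiently divisible powers of $\eta D^j$ and of $D^j$ differ by an element of $U$, and so agree on $V_U$.

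\smallskip
The next two lemmas are versions of standard facts in combinatorial anabelian geometry \cite[\S1]{hm}. We include proofs.

\begin{lemma}\label{centralizer}
For $\gamma\in\cS$ and $0\ne y\in\Zl$, the centralizer of $\gamma^y$ in $\pih$ is $\gamma^{\Zh}$. In particular, open subgroups of $\pih$ have trivial centralizer.
\end{lemma}
\begin{proof}
We may take $\gamma=\gamma_1$. If $\eta$ centralizes $\gamma_1^y$, then $[\eta\gamma_1\eta^{-1}]_U=[\gamma_1]_U$ for all $U$. By (A) and compactness, $\eta$ lies in $\gamma_i^{\Zh}\gamma_1^{\Zh}$ for $i=2$ and for $i=3$. Comparing classes in $H_1(S;\Zh)$ gives $\eta\in\gamma_1^{\Zh}$. The last assertion follows because $\gamma_1^{\Zh}\cap\gamma_2^{\Zh}=1$.
\end{proof}

\begin{lemma}\label{localize}
Let $Y\subset S$ be a closed annulus around a nonseparating curve, or the closure of its complement, and let $\sigma=\sigma_\ell\in\pih$. Suppose that for every $U$ the class $[\sigma]_U$ comes from the homology of the preimage of $Y$. Then $\sigma$ is conjugate into the closure of $\pi_1(Y)$.
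\end{lemma}
\begin{proof}
Let $X\to S$ be the cover with group $W=U\sigma^{\Zh}$, and let $Y'\subset X$ be the preimage of $Y$. A nonzero multiple of the class of $\sigma$ in $H_1(X;\Zl)$ comes from $H_1(Y';\Zl)$. So does the class itself, since $H_1(X,Y';\Zl)\cong H^1(X-Y';\Zl)$ is torsion free. Thus the fundamental groups of the components of $Y'$ together generate $W/U$. This is a cyclic $\ell$-group, so one of them already generates it. Hence $\sigma\in\eta\,\overline{\pi_1(Y)}\,\eta^{-1}U$ for some $\eta\in\pih$. By compactness, one $\eta$ works for all $U$.
\end{proof}

\begin{lemma}\label{fixed}
Let $\sigma\in\pih$. Suppose that for each isotopy class of nonseparating curves in $S$, the element $\sigma$ is fixed by some automorphism $\eta D^j$, where $\eta\in\pih$, $j\ne0$ and $D$ is a twist about a curve in that class. Then $\sigma=1$.
\end{lemma}
\begin{proof}
We may suppose that $\sigma=\sigma_\ell\ne1$. By (B), for every $U$ the class $[\sigma]_U$ is orthogonal to all lifts of all nonseparating curves. Let $Q$ be the complement of an open annulus around $\gamma_1$. A class orthogonal to the lifts of $\gamma_1$ comes from the preimage of $Q$. By Lemma \ref{localize}, after conjugation $\sigma$ is the image of a pro-$\ell$ element $\sigma'$ of $\widehat{\pi_1(Q)}$.

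Choose $U$ with $\sigma\notin U$, of index $m$. Let $U'\subset U$ be the subgroup on which the intersection number with $\gamma_1$ vanishes modulo $m$. The base component $\tilde Q\subset X_{U'}$ of the preimage of $Q$ corresponds to the kernel $K$ of $\widehat{\pi_1(Q)}\to\pih/U$. The element $\sigma'$ is nontrivial in the cyclic $\ell$-group $K\sigma'^{\Zh}/K$. It therefore has a nonzero class in the torsion-free $\Zl$-homology of the cover of $Q$ with group $K\sigma'^{\Zh}$. Hence $\sigma'^m$ has a nonzero class $v\in H_1(\tilde Q;\Ql)$.

The arcs $\gamma_i\cap Q$, $i\ge2$, cut $Q$ into a disc. So $v$ has nonzero intersection number with a lift to $\tilde Q$ of one of them. This lifted arc lies on a closed lift $\tilde\gamma_i\subset X_{U'}$, which has degree exactly $m$ over $\gamma_i$. Thus $\tilde\gamma_i$ maps bijectively to the lift of $\gamma_i$ in the $m$-fold cyclic cover dual to $\gamma_1$, and that lift passes once through each copy of $Q$. Therefore $\tilde\gamma_i$ meets $\tilde Q$ only in the given arc. It follows that $\langle[\sigma]_{U'},\tilde\gamma_i\rangle\ne0$, a contradiction.
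\end{proof}

\section{The point-pushing subgroups}\label{points}
Suppose that $g\ge2$ and $n\ge1$. Let $\G$ be a normal subgroup of $\G_{g,n}$ of finite index $e$, and let
$$s:\G\to\widehat{\G_{g,1}}$$
be a homomorphism lifting $\G\to\widehat{\G_g}$. Denote by $s_j:\G_{g,n}\to\G_{g,1}$ the map that forgets all marked points except $x_j$.

Fix $j$. Let $\Sigma$ be $S$ with the other marked points removed, and take $x_j$ as base point. Then $G=G_j=\pi_1(\Sigma)$ is the normal subgroup of $\G_{g,n}$ that pushes $x_j$, and $s_j$ restricts to the natural map $G\to\pi$. We use the same letter for an element of $G$ and its image in $\pi$. Put $N=N_j=G_j\cap\G$. The restriction $f:N\to\pih$ of $s$ satisfies
\begin{equation}\label{equivariant}
f(\phi(\nu))=s(\phi)(f(\nu))\quad\text{with}\quad s(\phi)\in\pih\, s_j(\phi)\qquad(\phi\in\G,\ \nu\in N).
\end{equation}

\begin{lemma}\label{mult}
For each prime $\ell$ there is $\kappa\in\Ql$ such that the class of $f(\nu)$ in $H_1(S;\Ql)$ is $\kappa\bar\nu$ for all $\nu\in N$.
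\end{lemma}
\begin{proof}
Let $\gamma\in\cS$. By (\ref{equivariant}), the class of $f(\gamma^e)$ is fixed by the $e$-th power of the twist about any curve disjoint from $\gamma$. So it is orthogonal to $\bar\gamma^\perp$, and Lemma \ref{max} applies. The resulting map $f_0$ satisfies $D^ef_0=f_0D^e=f_0$ for every nonseparating twist $D$. Only the zero vector is fixed by all the $D^e$, so $f_0=0$.
\end{proof}

\begin{lemma}\label{conjugate}
With $\kappa$ as above, $e\kappa\in\Zl$, and $f(\gamma^e)_\ell$ is conjugate in $\pih$ to $\gamma^{e\kappa}$ for every $\gamma\in\cS$.
\end{lemma}
\begin{proof}
Let $\delta\in G$ be a simple loop bounding a once-punctured disc. Every nonseparating curve of $S$ can be isotoped off this disc. By (\ref{equivariant}) and Lemma \ref{fixed}, $f(\delta^e)=1$.

Given $U$, choose a normal subgroup $N_U$ of finite index in $G$ with $N_U\subset f^{-1}(U)$. Let $\Sigma_U$ be the compactification of the corresponding cover of $\Sigma$. By the first paragraph, $f$ induces a map $H_1(\Sigma_U;\Ql)\to V_U$. By (\ref{equivariant}) and (B), this map commutes with the operators $\mathsf n$ attached to $\gamma$, so it sends the image of the first into the image of the second. Hence $[f(\gamma^e)]_U$ lies in the span of the lifts of $\gamma$. By Lemma \ref{localize}, $f(\gamma^e)_\ell$ is conjugate to $\gamma^y$ for some $y\in\Zl$. By Lemma \ref{mult}, $y=e\kappa$.
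\end{proof}

\begin{proposition}\label{rigid}
If $g\ge3$, then $f$ is either trivial or $\pih$-conjugate to $s_j|_N$.
\end{proposition}
\begin{proof}
Suppose first that $\kappa=0$ for every $\ell$. Then $f(\gamma^e)=1$ for all $\gamma\in\cS$, so $f\circ D^e=f$ for every nonseparating twist $D$, by (\ref{twistpower}). By (\ref{equivariant}) and Lemma \ref{fixed}, $f$ is trivial.

Now fix $\ell$ with $\kappa\ne0$. For $\gamma\in\cS$, set
$$\Phi(\gamma)=\{\eta\in\pih: f(\gamma^e)_\ell=\eta\gamma^{e\kappa}\eta^{-1}\}.$$
By Lemmas \ref{centralizer} and \ref{conjugate}, this is a left coset of $\gamma^{\Zh}$.

We claim that $\Phi(\alpha)$ meets $\Phi(\beta)$ whenever $\alpha$ and $\beta$ cross. Let $D$ be as in (\ref{identity}). Fix $U$ and $N_U$ as above, and let $k$ be sufficiently divisible. Choose $\eta\in\Phi(\beta)$. By (\ref{equivariant}) and (B),
$$[f(D^k(\beta^k))]_U-[f(\beta^k)]_U=(D^k-1)[f(\beta^k)]_U=\kappa\,(D^k-1)[\eta\beta^k\eta^{-1}]_U.$$
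Expand the left side by (\ref{identity}) in $G$, and the right side by (\ref{identity}) in $\pi$, using $D^k(\eta)\in U\eta$. After dividing by $k\kappa$, we get
$$\sum_{i=1}^k[\eta_i\alpha\eta_i^{-1}]_U=\sum_{i=1}^k[\eta\beta^i\alpha\beta^{-i}\eta^{-1}]_U$$
for suitable $\eta_i\in\pih$. We may take $\eta_k\in\Phi(\alpha)$, because $\beta^k\in N_U$. Pair both sides with $[\eta\beta\eta^{-1}]_U$. By (A), each term on the right gives $c$, and each term on the left gives $c$ or $0$. So all of them give $c$. The term $i=k$ shows that $U\Phi(\alpha)$ meets $U\Phi(\beta)$, and the claim follows by compactness.

Let $\phi\in\G_{g,n}$, and put $\beta_i=\phi(\gamma_i)$. These loops cross pairwise, and their classes form a basis of $H_1(S;\Zh)$. So $\Phi(\beta_i)\cap\Phi(\beta_k)$ is a single element $\eta_{ik}$ for $i\ne k$. For distinct $i,k,m$, the identity
$$(\eta_{ik}^{-1}\eta_{im})(\eta_{im}^{-1}\eta_{km})(\eta_{km}^{-1}\eta_{ik})=1$$
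has its factors in $\beta_i^{\Zh}$, $\beta_m^{\Zh}$ and $\beta_k^{\Zh}$. Passing to homology shows that each factor is trivial. Thus all the $\eta_{ik}$ equal one element $\eta(\phi)$.

If $\psi$ fixes two of the $\gamma_i$, then $\eta(\phi\psi)=\eta(\phi)$. By Lemma \ref{generation}, $\eta(\phi)$ is independent of $\phi$; this use of generators follows Putman \cite{putman}. So one element lies in $\Phi(\gamma)$ for every $\gamma\in\cS$. After conjugating $f$, we may assume that this element is $1$. For $\nu\in N$ and $\gamma\in\cS$ we then have
$$f(\nu)\gamma^{e\kappa}f(\nu)^{-1}=f(\nu\gamma^e\nu^{-1})_\ell=s_j(\nu)\gamma^{e\kappa}s_j(\nu)^{-1}.$$
By Lemma \ref{centralizer}, $s_j(\nu)^{-1}f(\nu)\in\gamma_1^{\Zh}\cap\gamma_2^{\Zh}=1$.
\end{proof}

Let $PB_n$ be the pure braid group of $S$, which is the kernel of $\G_{g,n}\to\G_g$. It is generated by the normal subgroups $G_j$. Its quotient by $N_1\cdots N_n$ is therefore a product of finitely many finite normal subgroups, so
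\begin{equation}\label{finiteindex}
N_1\cdots N_n\text{ has finite index in }PB_n.
\end{equation}

\section{Proofs of the main results}
\subsection{Proof of Theorem \ref{main}}
Let $\G_0\subset\G$ be a finite-index subgroup of $T_g$. A section of (\ref{birman}) or (\ref{profinite}) induces a section of the extension with kernel the maximal pro-$\ell$ quotient $\pi^{(\ell)}$ of $\pih$. Let $s$ be a section of that extension, viewed as a function on $\G_0'$ through the projection. Then $z(\phi)=s(\phi)\phi^{-1}\in\pi^{(\ell)}$ satisfies (\ref{cocycle}). For $F=\Ql$, the map $\pi\to\cP/\cP^4$ extends continuously, and hence equivariantly, to $\pi^{(\ell)}$ \cite[App.~A]{hain_matsumoto}. So $z$ gives a nilpotent section over $\G_0$, contrary to Theorem \ref{nilpotent}. The same argument shows that no homomorphism $\G\to\widehat{\G_{g,1}}$ lifts $\G\to\widehat{\G_g}$. \qed

\subsection{Proof of Corollary \ref{lie}}
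We use the following results of Hain \cite[\S\S3--4]{hain_inf}, valid for $g\ge3$. The Malcev Lie algebra $\fp$ of $\pi$ fits into an exact sequence $0\to\fp\to\ft_{g,1}\to\ft_g\to0$ of Lie algebras with mixed Hodge structures, and their weight filtrations are their lower central series.

A continuous section of $\ft_{g,1}\to\ft_g$ over $F$ exponentiates to a section $s$ on the $F$-points of the Malcev completions. Then $z(\phi)=s(\phi)\phi^{-1}\in\cP$ defines a nilpotent section over $T_g$, which is impossible. For the graded statement, enlarge $F$ so that it contains $\C$. Deligne's functorial splitting of the weight filtration identifies the exact sequence with the completion of its associated graded sequence. A graded section would therefore give a continuous one. \qed

\begin{remark}
When $g=3$, one cannot replace $\cP/\cP^4$ by $\cP/\cP^3$ in Theorem \ref{nilpotent}. The Lie algebra $\Gr^\bullet_L\ft_3$ is generated by the representation $\Lambda^3_0H=\Lambda^3H/(\theta\wedge H)$, whose exterior square does not contain $\fp_2$ (see \cite[\S1]{lw}). So the equivariant lift of the generators extends to a graded section modulo $\bigoplus_{m\ge3}\fp_m$. As above, this yields a map $T_{3,1}\to\cP/\cP^3$ over $\C$ satisfying (\ref{cocycle}).
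\end{remark}

\subsection{Proof of Theorem \ref{sections}}
We have $\pi_1^\alg(M)=\widehat{\G_1}$ for a finite-index subgroup $\G_1\subset\G_{g,n}$, and $\pi_1^\alg(C)$ is the fiber product of $\widehat{\G_1}$ and $\widehat{\G_{g,1}}$ over $\widehat{\G_g}$. A section is thus a homomorphism $s:\G_1\to\widehat{\G_{g,1}}$ lifting $\G_1\to\widehat{\G_g}$, and the tautological sections are the $s_j$. They are pairwise nonconjugate, since $s_i$ kills $G_j\cap\G_1$ exactly when $i\ne j$. The case $n=0$ is Theorem \ref{main}. For $n\ge1$, apply \S\ref{points} to a subgroup $\G\subset\G_1$ that is normal and of finite index in $\G_{g,n}$.

Suppose that $s$ is trivial on every $N_j$. By (\ref{finiteindex}), $s(\G\cap PB_n)$ is a finite subgroup of $\pih$, and hence trivial. Then $s|_\G$ descends to a finite-index subgroup of $\G_g$, contrary to Theorem \ref{main}.

By Proposition \ref{rigid}, we may therefore conjugate $s$ so that it agrees with $s_j$ on $N_j$ for some $j$. We finish by normality, as in \cite{chen_n,lw_section}. Each $\phi\in\G_1$ normalizes $N_j$, so $s(\phi)$ and $s_j(\phi)$ act in the same way on $s_j(N_j)$. The element $s_j(\phi)^{-1}s(\phi)\in\pih$ then centralizes an open subgroup, and it is trivial by Lemma \ref{centralizer}. \qed

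\subsection{Proof of Theorem \ref{all}}
Assume (iii). It suffices to choose a new point continuously over a finite cover of the moduli space. For $g=0$, normalize $(x_1,x_2,x_3)=(\infty,0,1)$ and add the point $1+\max_{i\ge2}|x_i|$. For $g=1$, the tangent line at $x_1$ is pulled back from $\M_{1,1}$, which has a finite cover homotopy equivalent to a graph. Over that cover we can choose a tangent direction and add a point near $x_1$. For $(g,n)=(2,0)$, add a Weierstrass point. So (iii) implies (i), and clearly (i) implies (ii).

By Theorem \ref{main}, it remains to rule out (ii) when $g\ge2$ and $n\ge1$. Suppose that $\G$ is a normal finite-index subgroup of $\G_{g,n}$ and that $\tilde s:\G\to\widehat{\G_{g,n+1}}$ is the restriction of a section. Call the new point $x_0$. Forgetting $x_1,\dots,x_n$ gives a map $s$ as in \S\ref{points}. Fix a prime $\ell$, and let $\kappa_j\in\Ql$ be the scalar of Lemma \ref{mult} for $N_j$.

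Put $\Lambda=\G\cap PB_n$. For $\omega\in H^1(S;\Ql)$, let $\omega_j\in H^1(\Lambda;\Ql)$ be its pullback by $s_j$, and let $\omega_0$ be its pullback by $s$. By (\ref{finiteindex}), $\omega_0=\sum_j\kappa_j\omega_j$. We now use the cohomology of configuration spaces, as Chen does in \cite{chen_n}. Take a symplectic basis $a^r,b^r$ of $H^1(S;\Z)$ and set
$$\mu_i=a^1_ib^1_i,\qquad\Theta_{ik}=\sum_{r=1}^g(a^r_ib^r_k-b^r_ia^r_k),\qquad\Delta_{ik}=\mu_i+\mu_k-\Theta_{ik}.$$
Thus $\Theta_{ii}=2g\mu_i$, and $\Delta_{ik}$ is the pullback of the class of the diagonal in $S\times S$.

The diagonal class vanishes on $PB_2$. It also vanishes on $\widehat{PB_2}$ with coefficients in $\Z/\ell^m$, since $H^2$ of a profinite completion with finite coefficients injects into $H^2$ of the group \cite[I.2.6]{serre}. By the profinite Birman sequences, $\widehat{PB_2}$ is the kernel of $\widehat{\G_{g,2}}\to\widehat{\G_g}$. So $\tilde s$, followed by forgetting all points except $x_0$ and $x_j$, maps $\Lambda$ into $\widehat{PB_2}$. As $\Lambda$ has a finite classifying space, we conclude that $\Delta_{0j}=0$ in $H^2(\Lambda;\Ql)$ for every $j\ge1$.

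Substituting $\omega_0=\sum\kappa_i\omega_i$ expresses $\Delta_{0j}$ as the pullback of a class $R_j\in H^2(S^n;\Ql)$. By transfer, $R_j$ vanishes on $PB_n$. By the Gysin sequence, it is then a linear combination of the $\Delta_{ik}$ with $1\le i<k\le n$. The K\"unneth component of $R_j$ in the $i$-th and $k$-th factors is $\kappa_i\kappa_k(a^1_ib^1_k-b^1_ia^1_k)$ plus a multiple of $\Theta_{ik}$. Since $g\ge2$, this forces $\kappa_i\kappa_k=0$ for $i\ne k$. Choose $j$ with $\kappa_i=0$ for all $i\ne j$. Then
$$R_j=(\kappa_j^2-2g\kappa_j+1)\mu_j.$$
This class has no mixed K\"unneth components, so it is zero. Hence $g^2-1$ is a square in $\Ql$ for every prime $\ell$. This is impossible, because $g^2-1$ is not a perfect square for $g\ge2$. \qed

\end{document}
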